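\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\snorm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title{A short proof of the quasipolynomial inverse theorem for the Gowers $U^{s+1}[N]$-norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Leng, Sah, and Sawhney that the inverse theorem for the Gowers $U^{s+1}[N]$-norm holds with quasipolynomial bounds. No equidistribution theory of nilsequences is used, and the only input beyond textbook results is the Bogolyubov--Ruzsa lemma of Sanders. The main step is a structure theorem for real-valued Freiman multihomomorphisms on cyclic groups, proved by induction on the number of variables.
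\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
We begin with the norms in question. Write $[N]=\{1,\ldots,N\}$, $\Z_q=\Z/q\Z$, and $e(t)=\exp(2\pi it)$.

\begin{definition}\label{def:gowers}
For $f\colon\Z_q\to\C$ put $\Delta_hf(x)=f(x)\ol{f(x+h)}$, and for a tuple $h=(h_1,\ldots,h_k)$ put $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_k}$. The Gowers norms on $\Z_q$ are given by
\[\snorm{f}_{U^k(\Z_q)}^{2^k}=\E_{x\in\Z_q,\,h\in\Z_q^k}\Delta_hf(x).\]
A function $f\colon[N]\to\C$ may be extended by zero to $\Z_q$ for any $q\ge2^kN$. The ratio
\[\snorm{f}_{U^k[N]}=\snorm{f}_{U^k(\Z_q)}/\snorm{1_{[N]}}_{U^k(\Z_q)}\]
is the same for all such $q$.
\end{definition}

Our purpose is to give a simpler proof of the following result of Leng, Sah, and Sawhney \cite[Theorem~1.2]{LSS24}. The terms relating to nilmanifolds have the same meaning as in their paper and are recalled in Section~\ref{sec:conventions}.

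\begin{theorem}\label{thm:main}
Let $s\ge1$ and $\delta\in(0,1/2)$, and set $L=\max(2,\log(1/\delta))$. If $f\colon[N]\to\C$ satisfies $|f|\le1$ and $\snorm{f}_{U^{s+1}[N]}\ge\delta$, then
\[\big|\E_{n\in[N]}f(n)\ol{F(g(n)\Gamma)}\big|\ge\eps\]
for some degree $s$ nilmanifold $G/\Gamma$ of dimension at most $d$ and complexity at most $M$, some polynomial sequence $g\colon\Z\to G$, and some $F\colon G/\Gamma\to\C$ of Lipschitz norm at most $K$, where
\[d\le L^{O_s(1)}\quad\text{and}\quad\eps^{-1},K,M\le\exp(L^{O_s(1)}).\]
\end{theorem}

\begin{remark*}
The group $G$ we construct is a product of groups of block unitriangular matrices, and one can take $M=1$.
\end{remark*}

Five results are used without proof: the Balog--Szemer\'edi--Gowers theorem, the Pl\"unnecke--Ruzsa inequality, the Bogolyubov--Ruzsa lemma of Sanders \cite{San12}, Minkowski's second theorem, and Mahler's transference theorem. They are stated in Appendix~\ref{app:hom}.

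\subsection{History and previous results}
Gowers \cite{Gow01} introduced the uniformity norms in his proof of Szemer\'edi's theorem and established a local inverse theorem for them. Nilmanifolds came to the subject from ergodic theory, notably through work of Host and Kra \cite{HK05} and Ziegler \cite{Zie07}. The global inverse theorem was conjectured by Green and Tao \cite{GT10}, who had proved the case $s=2$ in \cite{GT08}. Green, Tao, and Ziegler settled the case $s=3$ \cite{GTZ11} and then the general case \cite{GTZ12}, the latter without bounds. Another qualitative approach is due to Szegedy \cite{Sze12}. Manners \cite{Man18} obtained the first bounds for general $s$, doubly exponential in $\delta^{-O_s(1)}$, by classifying real-valued approximate polynomials.

Quasipolynomial bounds follow for $s=2$ from the work of Sanders \cite{San12}, and were obtained for $s=3$ by Leng \cite{Len23a} and for all $s$ by Leng, Sah, and Sawhney \cite{LSS24}. To our knowledge theirs has been the only proof of Theorem~\ref{thm:main}. It follows the scheme of \cite{GTZ12} and rests on Leng's equidistribution theorem for nilsequences \cite{Len23b}. It also requires quantitative treatments of degree-rank and multidegree filtrations, universal nilmanifolds, and nilcharacters. None of these appears below.

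Our route is closer to that of Manners, and to the one taken over $\mathbb{F}_p^n$ by Gowers and Mili\'cevi\'c \cite{GM20}, who reduce the inverse theorem to a structure theorem for Freiman multihomomorphisms. Mili\'cevi\'c \cite{Mil26} has recently made their structure theorem quasipolynomial, by methods quite different from those here. For the $U^4(\mathbb{F}_p^n)$-norm there are now also a shorter proof due to Peluse \cite{Pel26} and polynomial bounds due to Green and Peluse \cite{GP26}.

Several of our steps are borrowed. Section~\ref{sec:gowers} is an argument of Gowers \cite{Gow01}, and the decision to work with real-valued maps follows Manners \cite{Man18}. Lemma~\ref{lem:lattice} is a relative of the bracket polynomial lemmas of Green and Tao \cite{GT12} and Leng \cite{Len23a,Len23b}. Lemma~\ref{lem:sunflower} adapts the sunflower, Furstenberg--Weiss, and linearization arguments of \cite{GTZ11,GTZ12}, in the iteration-free form found in \cite{Len23a,LSS24}. The Cauchy--Schwarz argument for symmetry goes back to Green and Tao \cite{GT08} and Samorodnitsky \cite{Sam07}, and recovering a biased phase from its derivatives is an idea of Bogdanov and Viola \cite{BV10}. Bergelson and Leibman \cite{BL07} represented bracket polynomials by unitriangular matrices. What we believe to be new is the induction of Section~\ref{sec:structure}, which needs the sunflower argument only for expressions with a single bracket, together with the passage in Sections~\ref{sec:sym} and~\ref{sec:nil} from a bracket form to a nilsequence by exact identities.

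\subsection{Organization of the paper}
Section~\ref{sec:conventions} fixes definitions and Section~\ref{sec:outline} outlines the argument. Section~\ref{sec:gowers} attaches a multihomomorphism to $f$, and Sections~\ref{sec:sunflower} and~\ref{sec:structure} determine its structure. Section~\ref{sec:sym} symmetrizes the resulting bracket form and Section~\ref{sec:nil} completes the proof. Appendix~\ref{app:hom} proves the standard one-variable structure theorem, and Appendix~\ref{app:nil} constructs the nilmanifold.

\section{Conventions on nilmanifolds and complexity}\label{sec:conventions}

\subsection{Quantitative conventions}
From now on $s\ge1$ is fixed, $L\ge2$ is a parameter, and $p>s$ is an odd prime. Implied constants may depend on $s$. A quantity is \emph{moderate} if its absolute value is at most $\exp(L^{O(1)})$. We write $X\gtrsim Y$ if $X\ge\exp(-L^{O(1)})Y$, and we call a subset of a finite set \emph{dense} if its density is $\gtrsim1$. In each statement, the constants implicit in the conclusion depend only on $s$ and on the constants implicit in the hypotheses. When these words are applied to a family of objects, the constants are uniform over the family.

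We use two forms of pigeonholing freely. A function on a dense set which takes moderately many values is constant on a dense subset. A dense subset of a product $X\times Y$ has dense fibers over a dense subset of $X$.

Fractional parts $\{t\}$ lie in $[0,1)$ and are taken coordinatewise. For $b\in p^{-1}\Z$ and $x\in\Z_p$, both $\{bx\}$ and $e(bx)$ are well defined. We put $\wh{f}(\xi)=\E_{x\in\Z_p}f(x)e(-\xi x/p)$.

For $R\le L^{O(1)}$, a subspace of $\R^R$ is \emph{tame} if it is spanned by integer vectors with moderate entries.

\begin{fact}\label{fact:tame}
There are moderately many tame subspaces of $\R^R$. Each is the kernel of an $R\times R$ integer matrix with moderate entries. Coordinate projections of tame subspaces are tame, as are sums and intersections of $O(1)$ of them. If $W$ is tame, then $(W+\Z^R)\cap[0,1)^R$ meets moderately many cosets of $W$.
\end{fact}
\begin{proof}
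The first claim follows by counting bases. By Cramer's rule the orthogonal complement of a tame subspace is tame. This gives the second claim and reduces intersections to sums, and the claims for sums and projections are clear. Finally, if $W=\ker M$ with $M$ as in the second claim, then the coset of $y\in(W+\Z^R)\cap[0,1)^R$ is determined by $My$, which is an integer vector with moderate entries.
\end{proof}

\subsection{Nilmanifolds}
These definitions are those of \cite{GT12} and \cite[Sections~2--3]{LSS24}.

\begin{definition}\label{def:nil}
A \emph{nilmanifold $G/\Gamma$ of degree $s$} consists of a connected, simply connected nilpotent Lie group $G$, a discrete cocompact subgroup $\Gamma$, and closed connected subgroups $G=G_0=G_1\geqslant G_2\geqslant\cdots$ with $[G_i,G_j]\leqslant G_{i+j}$ and $G_{s+1}$ trivial. It has \emph{dimension $d$} and \emph{complexity at most $M$} if it comes with a basis $X_1,\ldots,X_d$ of the Lie algebra $\log G$ such that:
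\begin{itemize}
\item the structure constants are rationals of height at most $M$;
\item each $\log G_i$ is spanned by a final segment of the basis;
\item each $u\in G$ is uniquely of the form $\exp(t_1X_1)\cdots\exp(t_dX_d)$, and $u\in\Gamma$ exactly when all the coordinates $t_i$ are integers.
\end{itemize}
Put $|u|=\max_i|t_i|$. We give $G$ the largest metric with $d_G(x,y)\le|xy^{-1}|$ for all $x,y$, and $G/\Gamma$ the quotient metric. The Lipschitz norm of a function is the sum of its supremum norm and its Lipschitz constant. A map $g\colon\Z\to G$ is a \emph{polynomial sequence} if every $\partial_{h_1}\cdots\partial_{h_i}g$ takes values in $G_i$, where $\partial_hg(n)=g(n+h)g(n)^{-1}$.
\end{definition}

We call $\chi(n)=F(g(n)\Gamma)$ an \emph{admissible nilsequence of degree $s$} if $G/\Gamma$ has degree $s$, dimension $L^{O(1)}$, and complexity $1$, the sequence $g$ is polynomial, $|F|\le1$, and there is a moderate $K$ with
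\begin{equation}\label{eq:lip}
|F(ux\Gamma)-F(x\Gamma)|\le K|u|\qquad\text{for all }u,x\in G.
\end{equation}
By the definition of the metric, $F$ then has Lipschitz norm at most $K+1$. The sequence $e(\theta n)$ is admissible of degree $1$, and an admissible nilsequence of degree $s-1$ is also one of degree $s$. The product of two admissible nilsequences of degree $s$ is admissible. Indeed, use $G\times G'$ with the product filtration, and merge the two bases level by level, keeping the order within each. The coordinates of $(u,u')$ are then those of $u$ together with those of $u'$.

\subsection{Multihomomorphisms and bracket forms}
An \emph{additive quadruple} is a solution of $y_1+y_2=y_3+y_4$. By Cauchy--Schwarz, a subset of $\Z_p$ of density $\alpha$ contains at least $\alpha^4p^3$ of the $p^3$ additive quadruples. A \emph{$j$-line} in $\Z_p^k$ is obtained by fixing all coordinates except the $j$-th, and a \emph{$j$-quadruple} is an additive quadruple lying on a $j$-line.

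\begin{definition}
A map $\phi$ from $A\subseteq\Z_p^k$ to a real vector space is \emph{$j$-Freiman} if $\phi(y_1)+\phi(y_2)=\phi(y_3)+\phi(y_4)$ for every $j$-quadruple in $A$. It is a \emph{multihomomorphism} if it is $j$-Freiman for all $j\in[k]$. For $k=1$ this is the usual notion of a Freiman homomorphism.
\end{definition}

\begin{definition}\label{def:bracket}
A \emph{bracket form of type $S$} is a real-valued function of the variables $h_i\in\Z_p$, $i\in S$, given by an expression built according to the following rules:
\begin{itemize}
\item real constants have type $\emptyset$, and $\{h_i/p\}$ has type $\{i\}$;
\item if $\psi$ and $\psi'$ have type $S$, then so do $\psi+\psi'$ and $\{\psi\}$;
\item if $\psi$ and $\psi'$ have disjoint types $S$ and $S'$, then $\psi\psi'$ has type $S\cup S'$.
\end{itemize}
Its \emph{size} is the number of uses of these rules; the magnitude of the constants is unrestricted. A function on $\Z_p^S$ is \emph{degenerate} if it equals $\sum_{i\in S}r_i$ for some functions $r_i$ such that $r_i$ does not depend on $h_i$.
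\end{definition}

For example, $\alpha\{h_1/p\}\{\beta\{h_2/p\}\{h_3/p\}\}$ is a bracket form of type $[3]$. For a map $\pi\colon S\to[s]$ and $h\in\Z_p^s$ we write $h_\pi=(h_{\pi(i)})_{i\in S}$.

\section{Proof outline}\label{sec:outline}
We work on $\Z_p$ with $p\asymp N$. If $\snorm{f}_{U^{s+1}}\gtrsim1$, then for a dense set of $h\in\Z_p^{s-1}$ the function $\Delta_hf$ has a large Fourier coefficient at some integer $\phi(h)$. On a dense subset, $\phi$ is a multihomomorphism.

\subsection{Induction on the number of variables}
The main task is to show that a multihomomorphism agrees on a dense set with a bracket form plus a degenerate function. Consider the case of two variables. For fixed $h$, the one-variable theory gives
\[\phi(h,x)=\sum_{i=1}^ra_i(h)\{b_i(h)x\}+c(h)\]
for many $x$. Given an additive quadruple of values of $h$, the signed sum of the four expressions is often zero on a dense set of $x$. By the geometry of numbers, this must be explained by linear relations of moderate height among the $a_i$ and among the $b_i$. There are so few possible systems of relations that we can pigeonhole the whole system at once. After a linear change of coordinates, it says that in each relevant term one of $a_i,b_i$ is constant and the other is a Freiman homomorphism.

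When $h$ has several coordinates, the same argument applies in each direction. It shows that the coefficients are themselves multihomomorphisms in fewer variables, so we can induct. Nested brackets are produced by the induction, and we never have to analyze a relation between them. The proofs in \cite{GTZ12,LSS24} instead compare four nilsequences of degree $s-1$, and this is what calls for equidistribution theory there.

\subsection{Symmetrization and integration}
It follows that $f(h_1+\cdots+h_s)$ correlates with $e(\Phi(h))$ for a bracket form $\Phi$ of type $[s]$, up to bounded factors which each omit a variable. By Cauchy--Schwarz, exchanging two variables changes $e(\Phi)$ by a biased phase. A biased phase is a multiple of an average of its own derivatives, and those are built from factors which omit a variable. So we may replace $\Phi$ by a symmetric expression $\sum_\sigma\Psi(h_\sigma)$.

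If $\Psi$ were multilinear, this would be the main term of $\Psi(n,\ldots,n)$ at $n=h_1+\cdots+h_s$. The same holds exactly for a bracket form, provided that each fractional part in $\Psi(n,\ldots,n)$ is replaced by a suitable bounded representative modulo $1$. We obtain a nilsequence $\chi$ with $\snorm{f\ol{\chi}}_{U^s}\gtrsim1$, and finish by induction on $s$.

\subsection{Quantitative bounds}
All $L^{O(1)}$ coefficients are treated together, as a single vector-valued map. The number of successive losses therefore depends only on $s$, and each of them replaces $L$ by $L^{O(1)}$.

\section{On an argument of Gowers}\label{sec:gowers}
We will make repeated use of the following standard consequence of the theorem of Sanders. It is proved in Appendix~\ref{app:hom}. The bounds do not depend on $m$.

\begin{lemma}\label{lem:approx}
Let $B\subseteq\Z_p$ and $\phi\colon B\to\R^m$. Suppose there are maps $\phi_2,\phi_3,\phi_4\colon\Z_p\to\R^m$ such that a dense set of additive quadruples in $\Z_p$ satisfy
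\[x_1\in B\quad\text{and}\quad\phi(x_1)+\phi_2(x_2)=\phi_3(x_3)+\phi_4(x_4).\]
Then there is a set $X\subseteq B$, dense in $\Z_p$, on which $\phi$ is a Freiman homomorphism and
\[\phi(x)=a\{bx\}+c,\]
for some $r\le L^{O(1)}$, $a\in\R^{m\times r}$, $b\in(p^{-1}\Z\cap[0,1))^r$, and $c\in\R^m$.
\end{lemma}

\begin{lemma}\label{lem:gowers}
Let $s\ge2$, and let $f\colon\Z_p\to\C$ satisfy $|f|\le1$ and $\snorm{f}_{U^{s+1}}\gtrsim1$. Then there are a dense set $A\subseteq\Z_p^{s-1}$ and an integer-valued multihomomorphism $\phi$ on $A$ such that $|\wh{\Delta_hf}(\phi(h))|\gtrsim1$ for all $h\in A$.
\end{lemma}
\begin{proof}
By Parseval,
\[\snorm{f}_{U^{s+1}}^{2^{s+1}}=\E_{h\in\Z_p^{s-1}}\snorm{\Delta_hf}_{U^2}^4\le\E_{h\in\Z_p^{s-1}}\max_\xi|\wh{\Delta_hf}(\xi)|^2.\]
So there are a dense set $A$ and a map $\phi\colon A\to\{0,\ldots,p-1\}$ with the required Fourier bound. Keeping at least half of $A$, we may assume that the values of $\phi$ all lie on the same side of $p/2$. Then any congruence $\phi(y_1)+\phi(y_2)\equiv\phi(y_3)+\phi(y_4)\pmod p$ is an equality.

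It suffices to find, for a given $j$, a dense subset of $A$ on which $\phi$ is $j$-Freiman, since we may then treat $j=1,\ldots,s-1$ in turn. Take a $j$-line which meets $A$ in a dense set, and identify that set with $B\subseteq\Z_p$. Let $g$ be the derivative of $f$ with respect to the $s-2$ fixed coordinates, and put $w_y(t)=1_B(t)e(\phi(t)y/p)$. Then
\[1\lesssim\E_t1_B(t)|\wh{\Delta_tg}(\phi(t))|^2=\E_y\E_{x,t}\Delta_yg(x)\ol{\Delta_yg(x+t)}w_y(t)\le\E_y\max_\xi|\wh{w_y}(\xi)|\le\big(\E_y\snorm{w_y}_{U^2}^4\big)^{1/4}.\]
The quantity $\E_y\snorm{w_y}_{U^2}^4$ is the proportion of additive quadruples which lie in $B$ and satisfy the congruence above. Hence Lemma~\ref{lem:approx} gives a dense subset of $B$ on which $\phi$ is a Freiman homomorphism. Take the union of these subsets over all such lines.
\end{proof}

\section{Sunflower and linearization step}\label{sec:sunflower}
The next lemma takes the place of equidistribution theory.

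\begin{lemma}\label{lem:lattice}
Let $R\le L^{O(1)}$ and $b\in(p^{-1}\Z)^R$, and let $X\subseteq\Z_p$ be dense with $|X|\ge2$. Then
\[U=\operatorname{span}_\R\big(\{bx\}-\{bx'\}\colon x,x'\in X\big)\]
is tame, and $b\in U+\Z^R$.
\end{lemma}
\begin{proof}
The group $U+\Z^R$ contains $pb$, and it contains $nb$ for some integer $n$ prime to $p$ because $|X|\ge2$. So it contains $b$.

If $b\in\Z^R$ then $U=0$. Otherwise fix $x_0\in X$. The vectors $v_x=\{bx\}-\{bx_0\}$, for $x\in X$, are distinct, have Euclidean length at most $R^{1/2}$, span $U$, and lie in the lattice $\Lambda=U\cap(\Z^R+\Z b)$. By rounding coordinates in a basis chosen from the $v_x$, we see that each point of $U$ is within distance $R^{3/2}$ of $\Lambda$. Thus $\Lambda$ has a fundamental domain inside the ball of that radius in $U$. Its translates by the $v_x$ are disjoint and lie in the ball of radius $2R^{3/2}$, so
\[|X|\det\Lambda\le(4R^{3/2})^R.\]
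Since $U\cap\Z^R$ has index at most $p$ in $\Lambda$, its covolume is at most $(4R^{3/2})^Rp/|X|$, which is moderate. Its successive minima are all at least $1$, so by Minkowski's second theorem (Theorem~\ref{thm:geometry}(i)) they are all moderate.
\end{proof}

We now extract the consequences of the Freiman property in one direction.

\begin{lemma}\label{lem:sunflower}
Let $r\le L^{O(1)}$, let $j\in[k]$, and let $H\subseteq\Z_p^k$ be dense. For each $h\in H$ let $A_h\subseteq\Z_p$ be dense, and let $a(h)\in\R^{m\times r}$, $b(h)\in(p^{-1}\Z\cap[0,1))^r$, and $c(h)\in\R^m$. Suppose that the map
\begin{equation}\label{eq:fiber}
\phi(h,x)=a(h)\{b(h)x\}+c(h)\qquad(h\in H,\ x\in A_h)
\end{equation}
is $j$-Freiman. Then there are a dense set $H'\subseteq H$ and tame subspaces $V,E,W\leqslant\R^r$ such that:
\begin{enumerate}[(i)]
\item $a(h)V=0$ and $b(h)\in W+\Z^r$ for all $h\in H'$;
\item if $h,h'\in H'$ lie on a common $j$-line, then $a(h)|_E=a(h')|_E$ and $b(h)-b(h')\in E$;
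\item the maps $h\mapsto a(h)|_W$ and $h\mapsto b(h)\bmod V$ are $j$-Freiman on $H'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a $j$-quadruple $y=(y_1,y_2,y_3,y_4)$ in $H$, put $X_y=A_{y_1}\cap\cdots\cap A_{y_4}$ and
\[\mathbf{a}(y)=\big(a(y_1),a(y_2),-a(y_3),-a(y_4)\big)\in\R^{m\times4r},\qquad\mathbf{b}(y)=\big(b(y_1),\ldots,b(y_4)\big)\in\R^{4r}.\]
Since $\phi$ is $j$-Freiman, $\mathbf{a}(y)\{\mathbf{b}(y)x\}$ is constant as $x$ ranges over $X_y$.

\step{Step 1: Fixing one system of relations.}
For a $j$-line $\ell$ and $x\in\Z_p$, let $\alpha_{\ell,x}$ be the density in $\ell$ of $\{h\in H\cap\ell\colon x\in A_h\}$. Averaging over all $j$-quadruples in $\Z_p^k$, with $X_y$ empty if $y$ is not in $H$, we have
\[\E_y|X_y|/p\ge\E_{\ell,x}\alpha_{\ell,x}^4\ge(\E_{\ell,x}\alpha_{\ell,x})^4\gtrsim1.\]
So $X_y$ is dense for a dense set of $y$. If one of these sets $X_y$ is a single point then $p$ is moderate, and the lemma holds with $H'$ a single point, $V=E=0$, and $W=\R^r$. Otherwise we apply Lemma~\ref{lem:lattice} to $\mathbf{b}(y)$ and $X_y$, and pigeonhole using Fact~\ref{fact:tame}. This gives a dense set $\mathcal{Q}$ of $j$-quadruples and a single tame subspace $U\leqslant(\R^r)^4$ such that, for $y\in\mathcal{Q}$,
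\begin{equation}\label{eq:relations}
\mathbf{a}(y)U=0,\qquad\mathbf{b}(y)\in U+\Z^{4r},\qquad\mathbf{b}(y)\bmod U\text{ is independent of }y.
\end{equation}
With $*$ standing for an arbitrary vector, define the tame subspaces
\[V=\{v\colon(v,0,0,0)\in U\},\quad E=\{v\colon(v,0,*,0)\in U\},\quad W=\{v\colon(v,*,*,*)\in U\}.\]
There are $\eta\gtrsim1$ and a dense set $H_1\subseteq H$ such that each $h\in H_1$ is the first entry of at least $\eta p^2$ members of $\mathcal{Q}$. By \eqref{eq:relations}, (i) holds on $H_1$.

\step{Step 2: Sunflower.}
On each $j$-line $\ell$ choose points $t_2,t_3,t_4$ independently and uniformly. Keep a point $h\in H_1\cap\ell$ if $\mathcal{Q}$ contains both a quadruple of the form $(h,t_2,*,t_4)$ and one of the form $(h,*,t_3,*)$. These two events are independent and each has probability at least $\eta$. So for some choice of the points, the set $H_2$ of points kept is dense.

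Let $h,h'\in H_2\cap\ell$. Subtracting the values of $\mathbf{b}$ at their quadruples of the first form gives $(b(h)-b(h'),0,*,0)\in U$, so $b(h)-b(h')\in E$. Next let $v\in E$, say $(v,0,v',0)\in U$. Their quadruples of the second form give $a(h)v=a(t_3)v'=a(h')v$. Thus (ii) holds on $H_2$.

\step{Step 3: Linearization.}
Choose linear maps $\sigma_2,\sigma_3,\sigma_4\colon W\to\R^r$ with $(w,\sigma_2w,\sigma_3w,\sigma_4w)\in U$ for all $w\in W$. Let $\iota_i\colon\R^r\to\R^{4r}/U$ be induced by inclusion of the $i$-th block, so that $\ker\iota_1=V$. By \eqref{eq:relations}, every $y\in\mathcal{Q}$ satisfies
\[a(y_1)|_W+a(y_2)\sigma_2=a(y_3)\sigma_3+a(y_4)\sigma_4,\qquad\sum_{i=1}^4\iota_ib(y_i)=\text{constant}.\]
If $H_2$ is dense in a $j$-line $\ell$, then at least $\eta p^2|H_2\cap\ell|\gtrsim p^3$ members of $\mathcal{Q}$ have $y_1\in H_2\cap\ell$. So Lemma~\ref{lem:approx} applies to the map $h\mapsto(a(h)|_W,\iota_1b(h))$ on $H_2\cap\ell$, and makes it a Freiman homomorphism on a dense subset. Let $H'$ be the union of these subsets.
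\end{proof}

\section{Extracting a bracket form}\label{sec:structure}
We can now prove the structure theorem.

\begin{theorem}\label{thm:structure}
Let $0\le k\le s$ and $m\le L^{O(1)}$. Let $A\subseteq\Z_p^k$ be dense and let $\phi\colon A\to\R^m$ be a multihomomorphism. Then there is a dense subset of $A$ on which every coordinate of $\phi$ is the sum of a degenerate function and a bracket form of type $[k]$ and size $L^{O(1)}$.
\end{theorem}
\begin{proof}
For $k=0$ the map $\phi$ is a constant. Assume the result for at most $k$ variables, and let $\phi(h,x)$ be a multihomomorphism on a dense set $A\subseteq\Z_p^k\times\Z_p$.

\step{Step 1: Setup.}
For $h$ in a dense set $H\subseteq\Z_p^k$, the fiber of $A$ over $h$ is dense and so contains a dense set of additive quadruples. Lemma~\ref{lem:approx} then gives a representation \eqref{eq:fiber} on a dense subset $A_h$ of each such fiber. By padding with zeros we make $r$ independent of $h$. Apply Lemma~\ref{lem:sunflower} for $j=1,\ldots,k$ in turn, shrinking $H$ each time, and call the resulting subspaces $V_j,E_j,W_j$. For $S\subseteq[k]$ put
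\[V=\sum_{j\in[k]}V_j,\qquad Z_S=\bigcap_{j\in S}E_j\cap\bigcap_{j\in[k]}W_j,\]
where an empty intersection means $\R^r$. By Lemma~\ref{lem:sunflower}(i), $a(h)V=0$ for $h\in H$.

Write $V=\ker M$ for an $r\times r$ integer matrix $M$ with moderate entries. Choose a right inverse of $M\colon Z_S\to MZ_S$ and extend it to a linear map $N_S\colon\R^r\to Z_S$. Then
\begin{equation}\label{eq:section}
z-N_SMz\in V\qquad\text{for all }z\in Z_S.
\end{equation}
No bound on the entries of $N_S$ will be needed.

\step{Step 2: Separating the variables.}
Given $h,h^\circ\in\Z_p^k$ and $T\subseteq[k]$, let $h^T$ be the point which agrees with $h$ on $T$ and with $h^\circ$ elsewhere. By $k$ applications of Cauchy--Schwarz,
\[\E_{h,h^\circ}\prod_{T\subseteq[k]}1_H(h^T)\ge(|H|/p^k)^{2^k}.\]
So we may fix $h^\circ$ such that $H'=\{h\colon h^T\in H\text{ for all }T\}$ is dense. For $h\in H'$ and $S\subseteq[k]$, define
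\[a_S(h)=a(h)N_S,\qquad b_S(h)=\sum_{T\subseteq S}(-1)^{|S\setminus T|}b(h^T).\]
By inclusion--exclusion, $b(h)=\sum_Sb_S(h)$. We record three properties.
\begin{enumerate}[(a)]
\item \emph{We have $b_S(h)\in W_j+\Z^r$ for all $j$, and $b_S(h)\in E_j$ for $j\in S$.} The first claim follows from Lemma~\ref{lem:sunflower}(i). The second follows from Lemma~\ref{lem:sunflower}(ii) on pairing each $T\subseteq S\setminus\{j\}$ with $T\cup\{j\}$.
\item \emph{The map $Mb_S$ depends only on the coordinates in $S$, and it is a multihomomorphism on the projection of $H'$ to those coordinates.} Indeed, $Mb$ is a multihomomorphism on $H$ by Lemma~\ref{lem:sunflower}(iii), because $M$ kills every $V_j$. For $T\subseteq S$, the map $h\mapsto h^T$ sends a $j$-quadruple in the projection to a $j$-quadruple in $H$, which is constant if $j\notin T$.
\item \emph{The map $a_S$ depends only on the coordinates in $[k]\setminus S$, and it is a multihomomorphism on the projection of $H'$ to those coordinates.} The image of $N_S$ lies in $E_j$ for $j\in S$. Changing these coordinates one at a time and using Lemma~\ref{lem:sunflower}(ii), we get $a_S(h)=a(h^{[k]\setminus S})N_S$. The image also lies in every $W_j$, so Lemma~\ref{lem:sunflower}(iii) gives the second claim.
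\end{enumerate}

\step{Step 3: Rewriting $\phi$.}
We work on the dense set of pairs $(h,x)$ with $h\in H'$ and $x\in A_h$, and suppress $h$ from the notation. For $\R^r$-valued functions on this set, write $v\approx v'$ if $v-v'$ takes moderately many values. This relation is preserved by any fixed linear map.

By (a), the vector $\{b_Sx\}$ lies in $W_j+\Z^r$ for all $j$ and in $E_j+\Z^r$ for $j\in S$. By Fact~\ref{fact:tame} it takes moderately many values modulo each of these subspaces, and hence modulo their intersection. So $\{b_Sx\}\approx z_S$ for some function $z_S$ with values in $Z_S$. We also have
\[\{bx\}\approx\sum_S\{b_Sx\}\qquad\text{and}\qquad M\{b_Sx\}\approx\{Mb_Sx\},\]
since in each case the difference is an integer vector with moderate entries. It follows that
\[\{bx\}\approx\sum_Sz_S\approx\sum_SN_S\{Mb_Sx\}+\sum_S(z_S-N_SMz_S).\]
By \eqref{eq:section} the last sum lies in $V$, so it is killed by $a(h)$. Therefore
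\begin{equation}\label{eq:separated}
\phi(h,x)=\sum_{S\subseteq[k]}a_S(h)\{Mb_S(h)x\}+a(h)v(h,x)+c(h)
\end{equation}
for a function $v$ which takes moderately many values.

\step{Step 4: Completing the induction.}
By (b) and (c), the inductive hypothesis applies to the $2^{k+1}$ maps $a_S$ and $Mb_S$, whose targets have dimension $L^{O(1)}$. We treat them in turn. Each time, we apply the hypothesis on the set of points of the relevant projection over which $H'$ has a dense fiber, and replace $H'$ by the preimage of the resulting subset. On the final dense set $H'$ we have
\[a_S=\alpha_S+\sum_{i\in[k]\setminus S}\alpha_{S,i},\qquad Mb_S=\beta_S+\sum_{i\in S}\beta_{S,i}.\]
Here the entries of $\alpha_S$ and $\beta_S$ are bracket forms of size $L^{O(1)}$, of types $[k]\setminus S$ and $S$ respectively. The function $\alpha_{S,i}$ depends only on the coordinates outside $S\cup\{i\}$, and $\beta_{S,i}$ only on those in $S\setminus\{i\}$.

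Let $\wt{x}=p\{x/p\}$, which is an integer representing $x$ and a bracket form of type $\{k+1\}$. Then
\[\{Mb_Sx\}=\{\beta_S\wt{x}\}+\sum_{i\in S}\{\beta_{S,i}\wt{x}\}-v_S(h,x)\quad\text{with }v_S(h,x)\in\{0,\ldots,k\}^r.\]
Pass to a dense set of pairs $(h,x)$ on which $v$ and all the $v_S$ are constant. On this set
\[a_S\{Mb_Sx\}=\alpha_S\{\beta_S\wt{x}\}+\sum_{i\in[k]\setminus S}\alpha_{S,i}\{\beta_S\wt{x}\}+\sum_{i\in S}a_S\{\beta_{S,i}\wt{x}\}-a_Sv_S.\]
Each term indexed by $i$ is independent of $h_i$. The last term is independent of $x$, as are the last two terms of \eqref{eq:separated}. So $\phi$ differs by a degenerate function from $\sum_S\alpha_S\{\beta_S\wt{x}\}$, whose coordinates are bracket forms of type $[k+1]$ and size $L^{O(1)}$.
\end{proof}

\section{Symmetrization argument}\label{sec:sym}
In this section $s\ge2$. A function on $\Z_p^s$ is \emph{split} if it has the form $\prod_{i=1}^sB_i$, where $|B_i|\le1$ and $B_i$ does not depend on $h_i$. Products, conjugates, and translates of split functions are split. Define
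\[\snorm{F}_\Box=\sup_{B\text{ split}}|\E_{h\in\Z_p^s}F(h)B(h)|.\]
Applying Cauchy--Schwarz once in each variable removes the factors $B_i$ and gives the usual bound
\begin{equation}\label{eq:box}
\snorm{f(h_1+\cdots+h_s)}_\Box\le\snorm{f}_{U^s}.
\end{equation}

For real-valued functions on $\Z_p^s$, write $\Phi\sim\Phi'$ if $e(\Phi-\Phi')=\sum_l\lambda_lB^{(l)}$ for finitely many split functions $B^{(l)}$, with $\sum_l|\lambda_l|$ moderate. Such relations may be reversed, and $O(1)$ of them may be added, subtracted, or chained. They are preserved by permuting or dilating the variables. By the triangle inequality,
\begin{equation}\label{eq:replace}
\Phi\sim\Phi'\ \text{ and }\ \snorm{Fe(\Phi)}_\Box\gtrsim1\quad\text{imply}\quad\snorm{Fe(\Phi')}_\Box\gtrsim1.
\end{equation}

\begin{lemma}\label{lem:homogeneous}
Let $\psi$ be an integer-valued bracket form of type $[s-1]$ and size $L^{O(1)}$, and put $\Phi(h)=\psi(h_1,\ldots,h_{s-1})\{h_s/p\}$. Then, uniformly for integers $1\le q\le s!$ and $t\in\Z_p^s$,
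\[\Phi(qh+t)\sim q^s\Phi(h).\]
\end{lemma}
\begin{proof}
For a bracket form $\omega$ of type $S\subseteq[s]$, put $\wt{\omega}(h)=\omega(qh+t)$ and $D\omega=\wt{\omega}-q^{|S|}\omega$. We claim that if $\omega$ has size $l$, then there is a list of at most $\exp(O(l))$ degenerate functions on $\Z_p^S$ such that $D\omega$ agrees at each point with a member of the list. We induct on the expression.
\begin{itemize}
\item If $S=\emptyset$ then $D\omega=0$. If $S\neq\emptyset$ then constants are degenerate, and $D\{h_i/p\}$ takes at most $q+1$ values.
\item For sums and products, the list sizes multiply. This follows from $D(\omega+\omega')=D\omega+D\omega'$ and, for $\omega,\omega'$ of disjoint types $S,S'$, from $D(\omega\omega')=(D\omega)\wt{\omega'}+q^{|S|}\omega D\omega'$.
\item At a point where $D\omega=\sum_{i\in S}r_i$, the difference $D\{\omega\}-\sum_{i\in S}\{r_i\}$ is an integer of size $O(1)$. So a fractional part multiplies the list size by $O(1)$.
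\end{itemize}
This proves the claim. As $\psi$ is integer-valued,
\[\Phi(qh+t)-q^s\Phi(h)\equiv q(D\psi)\{h_s/p\}+\wt{\psi}\{t_s/p\}\pmod1.\]
Partition $\Z_p^{s-1}$ into moderately many sets on each of which $D\psi$ agrees with a degenerate function. The indicator of one such set does not depend on $h_s$, so its product with $e(\Phi(qh+t)-q^s\Phi(h))$ is split. Now sum over the sets.
\end{proof}

\begin{lemma}\label{lem:sym}
Let $f\colon\Z_p\to\C$ satisfy $|f|\le1$ and $\snorm{f}_{U^{s+1}}\gtrsim1$. Then there is a product $\Psi$ of two bracket forms of size $L^{O(1)}$, of types $[s-1]$ and $\{s\}$, such that
\begin{equation}\label{eq:symmetric}
\Big\|f(h_1+\cdots+h_s)\,e\Big(-\sum_{\sigma\in\mathfrak{S}_s}\Psi(h_\sigma)\Big)\Big\|_\Box\gtrsim1.
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi$ be given by Lemma~\ref{lem:gowers}.

\step{Step 1: Setup.}
By Theorem~\ref{thm:structure}, on a dense set we have $\phi=\psi_0+\sum_{i<s}r_i$, where $\psi_0$ is a bracket form of type $[s-1]$ and size $L^{O(1)}$, and $r_i$ does not depend on $h_i$. Put $\psi=\psi_0-\{\psi_0\}$. The integer $\phi-\psi-\sum_i\lfloor r_i\rfloor$ lies in $[0,s)$, so it equals some constant $c_0$ on a dense subset. Define $\xi=\psi+\sum_i\lfloor r_i\rfloor+c_0$ on all of $\Z_p^{s-1}$. By positivity,
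\begin{equation}\label{eq:fourier}
\E_{h\in\Z_p^{s-1}}|\wh{\Delta_hf}(\xi(h))|^2\gtrsim1.
\end{equation}
Let $\Phi(h)=\psi(h_1,\ldots,h_{s-1})\{h_s/p\}$. Then $e(\xi(h_1,\ldots,h_{s-1})h_s/p)$ is the product of $e(\Phi(h))$ and a split function.

\step{Step 2: Cauchy--Schwarz.}
Fix $i<s$ and let $\tau$ be the transposition of $i$ and $s$. Write $y$ for $h_i$ and $h'$ for the other $s-2$ variables in \eqref{eq:fourier}. Put $g=\Delta_{h'}f$, and suppress dependence on $h'$. Since the Fourier coefficients in \eqref{eq:fourier} are at most $1$, there are numbers $\theta(y)$ of modulus $1$ with
\[\E_{h',x}\,g(x)\,\E_y\theta(y)\ol{g(x+y)}e(-\xi(y)x/p)\gtrsim1.\]
By Cauchy--Schwarz,
\[\E_{h',x,y,y'}\theta(y)\ol{\theta(y')}\,\ol{g(x+y)}g(x+y')\,e\big((\xi(y')-\xi(y))x/p\big)\gtrsim1.\]
Substitute $x=z-y-y'$ and put $B_z(y)=\theta(y)g(z-y)e(-\xi(y)(z-y)/p)$. The bound becomes
\[\E_z\E_{h',y,y'}B_z(y)\ol{B_z(y')}\,e\big((\xi(y)y'-\xi(y')y)/p\big)\gtrsim1.\]
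Fix a suitable $z$ and rename $y'$ as $h_s$. With $\Theta(h)=\Phi(h)-\Phi(h_\tau)$, we have found a split function $B$ such that $\mu=\E_he(\Theta(h))B(h)$ satisfies $|\mu|\gtrsim1$.

\step{Step 3: From bias to symmetry.}
For every $h\in\Z_p^s$ we have the identity
\[e(\Theta(h))=\ol{\mu}^{-1}\,\E_{t\in\Z_p^s}\,e\big(\Theta(h)-\Theta(h+t)\big)\ol{B(h+t)}.\]
Lemma~\ref{lem:homogeneous} with $q=1$ gives $\Theta(h)\sim\Theta(h+t)$ uniformly in $t$. So the identity shows that $\Theta\sim0$. The transpositions $\tau$ generate $\mathfrak{S}_s$, and hence $\Phi(h)\sim\Phi(h_\sigma)$ for all $\sigma\in\mathfrak{S}_s$.

Let $q=s!$ and let $q'$ be an integer with $qq'\equiv1\pmod p$. Using Lemma~\ref{lem:homogeneous} once more,
\begin{equation}\label{eq:divide}
\Phi(h)\sim q^s\Phi(q'h)\sim q^{s-1}\sum_{\sigma\in\mathfrak{S}_s}\Phi(q'h_\sigma).
\end{equation}

\step{Step 4: Returning to $f$.}
Expanding the square in \eqref{eq:fourier} gives
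\[\E_x\E_{h\in\Z_p^s}\Delta_hf(x)\,e(\xi(h_1,\ldots,h_{s-1})h_s/p)\gtrsim1.\]
One of the $2^s$ factors of $\Delta_hf(x)$ is $f(x+h_1+\cdots+h_s)$, conjugated $s$ times, and each of the others omits some $h_i$. So for some $x$,
\[\snorm{f(x+h_1+\cdots+h_s)\,e((-1)^s\Phi(h))}_\Box\gtrsim1.\]
By translating $h_1$ and using Lemma~\ref{lem:homogeneous} and \eqref{eq:replace}, we may take $x=0$. Now \eqref{eq:replace} and \eqref{eq:divide} give \eqref{eq:symmetric} with $\Psi(h)=(-1)^{s+1}q^{s-1}\Phi(q'h)$. This has the required shape because $\{q'h_i/p\}=\{q'\{h_i/p\}\}$.
\end{proof}

\section{Extracting a nilsequence}\label{sec:nil}
Nilmanifolds enter only through the next lemma, which is proved in Appendix~\ref{app:nil}. It places no restriction on the coefficients of the polynomials.

\begin{lemma}\label{lem:realize}
There is $\eta>0$, depending only on $s$, with the following property. Let $D\le L^{O(1)}$. Give the variable $n$ weight $1$, and give the variables $v_1,\ldots,v_D$ weights $w_1,\ldots,w_D\in[s]$ with $w_D=s$. For $j\in[D]$, let $Q_j(n,v_1,\ldots,v_{j-1})$ be a real polynomial whose monomials have weight at most $w_j$. Let $v^\circ\in[0,s^s]^{D-1}$. Then there is an admissible nilsequence $\chi$ of degree $s$ such that
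\[\chi(n)=e(Q_D(n,v))\]
whenever $n\in\Z$ and $v\in\R^{D-1}$ satisfy $\snorm{v-v^\circ}_\infty\le\eta$ and
\begin{equation}\label{eq:tower}
v_j\equiv Q_j(n,v_1,\ldots,v_{j-1})\pmod1\qquad\text{for all }j<D.
\end{equation}
\end{lemma}

We regard a sequence $\chi$ as a function on $\Z_p$ by using the representatives in $[p]$.

\begin{lemma}\label{lem:induct}
Let $s\ge2$, and let $f\colon\Z_p\to\C$ satisfy $|f|\le1$ and $\snorm{f}_{U^{s+1}}\gtrsim1$. Then $\snorm{f\ol{\chi}}_{U^s}\gtrsim1$ for some admissible nilsequence $\chi$ of degree $s$.
\end{lemma}
\begin{proof}
Let $\Psi$ be given by Lemma~\ref{lem:sym}.

\step{Step 1: Unwinding the bracket form.}
List as $u_1,\ldots,u_{D-1}$ the fractional parts of nonempty type which occur in the expression for $\Psi$, including those of the form $\{h_i/p\}$, with inner ones listed first. Then $D\le L^{O(1)}$. Let $S_j$ be the type of $u_j$. By the shape of $\Psi$, we have $|S_j|<s$.

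If $u_j=\{h_i/p\}$, put $Q_j=n/p$. Otherwise, multiplying out gives $u_j=\{Q_j(u_1,\ldots,u_{j-1})\}$, where $Q_j$ is a real linear combination of monomials $u_{j_1}\cdots u_{j_l}$ for which $S_{j_1},\ldots,S_{j_l}$ partition $S_j$. In the same way $\Psi=Q_D(u_1,\ldots,u_{D-1})$, with $S_D=[s]$. These polynomials meet the hypothesis of Lemma~\ref{lem:realize} with $w_j=|S_j|$.

\step{Step 2: Polarization.}
For $h\in\Z_p^s$, let $n\in[p]$ represent $h_1+\cdots+h_s$, and for $j<D$ put
\[v_j(h)=\sum_{\pi\colon S_j\to[s]}u_j(h_\pi)\in[0,s^s],\]
where the sum is over all maps $\pi$. If $u_j=\{h_i/p\}$, then $v_j(h)\equiv n/p\pmod1$. In the other cases, a map on $S_j$ is the same thing as a choice of map on each part of a partition of $S_j$. Expanding each monomial of $Q_j$ therefore gives
\[Q_j(v_1(h),\ldots,v_{j-1}(h))=\sum_{\pi\colon S_j\to[s]}Q_j(u_1,\ldots,u_{j-1})(h_\pi).\]
For $j<D$ the right side is congruent to $v_j(h)$ modulo $1$, so $v(h)$ satisfies \eqref{eq:tower}. For $j=D$ we obtain
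\begin{equation}\label{eq:polarize}
Q_D(v(h))=\sum_{\pi\colon[s]\to[s]}\Psi(h_\pi).
\end{equation}

\step{Step 3: Localization.}
Partition $\Z_p^s$ into cells according to the values of $\lfloor s^su_j(h_\pi)/\eta\rfloor$, for all $j<D$ and all $\pi\colon S_j\to[s]$. There are $\exp(O(D))$ cells. Since $|S_j|<s$, each $u_j(h_\pi)$ omits a variable, so the indicator of each cell is split. By \eqref{eq:symmetric} and the triangle inequality, some cell $C$ satisfies
\[\Big\|f(h_1+\cdots+h_s)1_C(h)\,e\Big(-\sum_{\sigma\in\mathfrak{S}_s}\Psi(h_\sigma)\Big)\Big\|_\Box\gtrsim1.\]
Let $v^\circ$ be the value of $v$ at some point of $C$, and take $\chi$ from Lemma~\ref{lem:realize}. For $h\in C$ we have $\snorm{v(h)-v^\circ}_\infty\le\eta$, so $\chi(n)=e(Q_D(v(h)))$. By \eqref{eq:polarize},
\[1_C(h)\,e\Big(-\sum_{\sigma\in\mathfrak{S}_s}\Psi(h_\sigma)\Big)=\ol{\chi(n)}\cdot1_C(h)\prod_{\pi\text{ not surjective}}e(\Psi(h_\pi)).\]
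The factor multiplying $\ol{\chi(n)}$ is split. Hence $\snorm{(f\ol{\chi})(h_1+\cdots+h_s)}_\Box\gtrsim1$, and the lemma follows from \eqref{eq:box}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that if $f\colon\Z_p\to\C$ satisfies $|f|\le1$ and $\snorm{f}_{U^{s+1}}\gtrsim1$, then $|\E_{n\in[p]}f(n)\ol{\chi(n)}|\gtrsim1$ for some admissible nilsequence $\chi$ of degree $s$. For $s=1$ this follows from $\snorm{f}_{U^2}^4\le\max_\xi|\wh{f}(\xi)|^2$. For $s\ge2$, Lemma~\ref{lem:induct} gives $\chi_1$ with $\snorm{f\ol{\chi_1}}_{U^s}\gtrsim1$. By induction, $f\ol{\chi_1}$ correlates with an admissible nilsequence $\chi_2$ of degree $s-1$, and we take $\chi=\chi_1\chi_2$.

Now let $f$ and $L$ be as in the theorem. Choose a prime $p$ with $2^{s+1}N\le p\le2^{s+2}N$ and extend $f$ by zero to $\Z_p$. Since $\snorm{1_{[N]}}_{U^{s+1}(\Z_p)}\ge N/p$, we have $\snorm{f}_{U^{s+1}(\Z_p)}\ge2^{-s-2}\delta\gtrsim1$. The nilsequence found above then satisfies
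\[|\E_{n\in[N]}f(n)\ol{\chi(n)}|\ge|\E_{n\in[p]}f(n)\ol{\chi(n)}|\ge\exp(-L^{O_s(1)}),\]
and admissibility gives the bounds on $d$, $M$, and $K$.
\end{proof}

\appendix

\section{On approximate homomorphisms}\label{app:hom}
We first state the results quoted in this paper. Write $\mathsf{E}(Y)$ for the number of additive quadruples in $Y$.

\begin{theorem}\label{thm:additive}
Let $Y$ be a finite nonempty subset of an abelian group and let $K\ge2$. The implied constants below are absolute.
\begin{enumerate}[(i)]
\item \textup{(Balog--Szemer\'edi--Gowers; see \cite[Section~2.5]{TV06}.)} If $\mathsf{E}(Y)\ge|Y|^3/K$, then some $Y'\subseteq Y$ has $|Y'|\ge K^{-O(1)}|Y|$ and $|Y'+Y'|\le K^{O(1)}|Y'|$.
\item \textup{(Pl\"unnecke--Ruzsa; see \cite[Section~6.5]{TV06}.)} If $|Y+Y|\le K|Y|$, then $|kY-lY|\le K^{k+l}|Y|$ for all $k,l\ge0$.
\item \textup{(Sanders \cite[Theorem~1.1]{San12}.)} If $|Y+Y|\le K|Y|$, then $2Y-2Y$ contains a set
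\[P=P_0+\{n_1z_1+\cdots+n_dz_d\colon n_i\in\Z,\ |n_i|\le N_i\},\]
where $P_0$ is a finite subgroup, all the sums displayed are distinct, $d=O(\log^6 2K)$, and $|P|\ge\exp(-O(\log^7 2K))|Y|$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{See \cite[Chapter~VIII]{Cas59}}]\label{thm:geometry}
Let $\Lambda$ be a lattice of full rank in a $d$-dimensional Euclidean space.
\begin{enumerate}[(i)]
\item \textup{(Minkowski.)} The product of the successive minima of $\Lambda$ for the Euclidean norm is at most $d^{d/2}\det\Lambda$.
\item \textup{(Mahler.)} If every nonzero vector of $\Lambda$ has length at least $\lambda$ in some norm, then the dual lattice contains $d$ independent vectors of length at most $(d!)^2/\lambda$ in the dual norm.
\end{enumerate}
\end{theorem}

Statements like Lemma~\ref{lem:approx} are well known; compare \cite[Section~10]{GT08} and \cite[Appendix~A]{LSS24}. We include a proof of the real-valued form which we use.

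\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Let $Y_1,\ldots,Y_4\subseteq\Z_p\times\R^m$ be the graphs of $\phi,\phi_2,\phi_3,\phi_4$.

\step{Step 1: Finding a progression.}
By two applications of Cauchy--Schwarz, the number of solutions to $y_1+y_2=y_3+y_4$ with $y_i\in Y_i$ is at most $\prod_i\mathsf{E}(Y_i)^{1/4}\le\mathsf{E}(Y_1)^{1/4}p^{9/4}$. Thus $\mathsf{E}(Y_1)\gtrsim p^3$, and in particular $|Y_1|\gtrsim p$. Theorem~\ref{thm:additive} now gives $Y\subseteq Y_1$ and a progression $P\subseteq2Y-2Y$ with
\[d\le L^{O(1)},\qquad|Y|,|P|\gtrsim p,\qquad|P|\le|Y-P|\le|3Y-2Y|\lesssim p.\]
The subgroup $P_0$ is either trivial or $\Z_p\times\{0\}$. In the second case we replace it by one more generator $(1,0)$, with $N_i=(p-1)/2$. We may also assume that every $N_i$ is a positive integer.

Since $\sum_{t\in Y-P}|Y\cap(t+P)|=|Y||P|$, some $t$ has $|Y\cap(t+P)|\gtrsim p$. So there is a dense set $X\subseteq B$ such that, for $x\in X$,
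\begin{equation}\label{eq:progression}
(x,\phi(x))=t+\sum_{i=1}^dn_i(x)z_i,\qquad n(x)\in\Z^d,\quad\snorm{n(x)}\le1,
\end{equation}
where $\snorm{n}=\max_i|n_i|/N_i$.

\step{Step 2: Recovering the coordinates.}
Let $\pi\colon\Z^d\to\Z_p$ send $n$ to the first component of $\sum_in_iz_i$, and put $\Lambda=\ker\pi$. Let $\lambda\in\Lambda$ be nonzero. The points $n(x)+j\lambda$, for $x\in X$ and integers $0\le j\le1/\snorm{\lambda}$, are distinct and have norm at most $2$. Hence
\[|X|/\snorm{\lambda}\le\prod_i(4N_i+1)\le2^d|P|,\]
so $\snorm{\lambda}\gtrsim1$. By Theorem~\ref{thm:geometry}(ii), the dual lattice contains independent vectors $\zeta_1,\ldots,\zeta_d$ for which every $\zeta_i\cdot n(x)$ is moderate.

The homomorphism $n\mapsto\zeta_i\cdot n\bmod1$ vanishes on $\ker\pi$, so it equals $b_i\pi(n)\bmod1$ for some $b_i\in p^{-1}\Z\cap[0,1)$. By \eqref{eq:progression}, $\zeta_i\cdot n(x)-\{b_ix\}$ is then constant modulo $1$ on $X$. As it is also moderate, we may pass to a dense subset of $X$ on which it is constant for every $i$. Solving for $n(x)$ and substituting in \eqref{eq:progression} gives $\phi(x)=a\{bx\}+c$.

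Finally, pass to a dense subset on which each $\lfloor2\{b_ix\}\rfloor$ is constant. For an additive quadruple in this subset, $\{bx_1\}+\{bx_2\}-\{bx_3\}-\{bx_4\}$ is an integer vector with entries in $(-1,1)$. It is therefore zero, and $\phi$ is a Freiman homomorphism there.
\end{proof}

\section{Construction of the nilmanifold}\label{app:nil}
The congruences \eqref{eq:tower} become linear once every monomial is treated as a separate coordinate.

\begin{proof}[Proof of Lemma~\ref{lem:realize}]
Introduce variables $y_1,\ldots,y_D$ of weights $w_1,\ldots,w_D$, and define $v_1,\ldots,v_D$ recursively as polynomials in $n$ and $y$ by
\[v_j=y_j+Q_j(n,v_1,\ldots,v_{j-1}).\]
Thus \eqref{eq:tower} says that $y_1,\ldots,y_{D-1}$ are integers.

\step{Step 1: Passing to matrices.}
Consider the monomials $y^\alpha$ of weight $w(\alpha)\le s$, including $1$. Their number $m$ is at most $(D+1)^s$. Order them by weight, breaking ties by the exponent of $y_D$, then by that of $y_{D-1}$, and so on. This order is compatible with multiplication. The last monomial is $y_D$, and no other one involves $y_D$; we denote its index by $\star$.

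By induction, $v_j-y_j$ is a polynomial in $n,y_1,\ldots,y_{j-1}$ whose monomials have weight at most $w_j$. Every monomial in $y$ occurring in it therefore precedes $y_j$. It follows that
\[(v^\alpha)_\alpha=T(n)(y^\alpha)_\alpha\]
for a lower unitriangular $m\times m$ matrix $T(n)$ of polynomials, with $\deg T_{\alpha\beta}\le w(\alpha)-w(\beta)$.

For $i\ge0$, let $\mathcal{R}_i$ be the space of $m\times m$ matrices $X(n)$ of real polynomials with $\deg X_{\alpha\beta}\le w(\alpha)-w(\beta)-i$, where a negative bound forces the entry to vanish. Then $\mathcal{R}_i\mathcal{R}_j\subseteq\mathcal{R}_{i+j}$ and $\mathcal{R}_{s+1}=0$. The space $\mathcal{R}_0$ contains $T$ and all constant lower triangular matrices.

\step{Step 2: The nilmanifold.}
For $i\ge1$, let $\mathfrak{g}_i$ consist of the constant matrices in $\mathcal{R}_i$, and put $G_i=I+\mathfrak{g}_i$. Let $G=G_0=G_1$, and let $\Gamma$ be the group of integer matrices in $G$. Since $\mathfrak{g}_i\mathfrak{g}_j\subseteq\mathfrak{g}_{i+j}$, we have $[G_i,G_j]\leqslant G_{i+j}$, and $G_{s+1}$ is trivial.

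As a basis of $\log G=\mathfrak{g}_1$, take the matrix units $E_{\alpha\beta}$ with $w(\alpha)>w(\beta)$, in increasing order of their level $w(\alpha)-w(\beta)$. The structure constants are $0$ and $\pm1$, and each $\mathfrak{g}_i$ is spanned by a final segment. We have $\exp(tE_{\alpha\beta})=I+tE_{\alpha\beta}$, and the entries of level $i$ add under multiplication in $G_i$. So the level $1$ coordinates of $u\in G$ must be its level $1$ entries, and removing the corresponding factors on the left leaves an element of $G_2$. Continuing through the levels, we find that $u$ has unique coordinates and that they are integers exactly when $u\in\Gamma$. Thus $G/\Gamma$ has degree $s$, dimension at most $m^2$, and complexity $1$.

\step{Step 3: The polynomial sequence.}
Reduce $T(0)$ by adding integer multiples of later columns to earlier ones, working through the rows from top to bottom. This gives $T(0)=B\gamma$, where $B$ and $\gamma$ are lower unitriangular, $\gamma$ has integer entries, and $B$ has entries in $[0,1]$. Put
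\[g(n)=B^{-1}T(n)\gamma^{-1}\in\mathcal{R}_0.\]
The entries of $g$ with $w(\alpha)=w(\beta)$ are constant and $g(0)=I$, so $g$ takes values in $G$. If $X\in I+\mathcal{R}_i$ takes values in $G$, then $X^{-1}=\sum_{l\le s}(I-X)^l$ lies in $\mathcal{R}_0$, and so
\[\partial_hX(n)=I+(X(n+h)-X(n))X(n)^{-1}\in I+\mathcal{R}_{i+1}.\]
By induction every $i$-fold derivative of $g$ lies in $I+\mathcal{R}_i$, and hence takes values in $G_i$. So $g$ is a polynomial sequence.

\step{Step 4: The function.}
Let $\kappa(t)=\max(0,1-|t|)$, so that $\sum_{l\in\Z}\kappa(t+l)=1$. Let $\tau\colon\R\to[0,1]$ have Lipschitz constant $8$, equal $1$ on $[-1/8,1/8]$, and vanish outside $[-1/4,1/4]$. For $\zeta\in\R^m$ and $x\in G$, define
\[\rho(\zeta)=\kappa(\zeta_\star)e(\zeta_\star)\prod_{\alpha\ne\star}\tau\big(\zeta_\alpha-(v^\circ)^\alpha\big),\qquad F(x\Gamma)=\sum_{z\in\Z^m}\rho(Bxz).\]
The function $F$ is well defined because $\Gamma$ preserves $\Z^m$. As $Bx$ is lower unitriangular, there is at most one choice of $(z_\alpha)_{\alpha\ne\star}$ for which all the factors $\tau$ are nonzero. So the sum has at most two nonzero terms, and $|F|\le1$.

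Put $\chi(n)=F(g(n)\Gamma)=\sum_{z\in\Z^m}\rho(T(n)z)$. Each monomial has degree at most $s$ and $v^\circ\in[0,s^s]^{D-1}$. We may therefore choose $\eta$, in terms of $s$ alone, so that $\snorm{v-v^\circ}_\infty\le\eta$ implies $|v^\alpha-(v^\circ)^\alpha|\le1/8$ for all $\alpha\ne\star$. Suppose that $n$ and $v$ are as in the lemma, and let $y_1,\ldots,y_{D-1}$ be the corresponding integers. The choice $z_\alpha=y^\alpha$ for $\alpha\ne\star$ makes every factor $\tau$ equal to $1$, so it is the only choice which contributes. For this choice the last coordinate of $T(n)z$ is $z_\star+Q_D(n,v)$. Summing over $z_\star\in\Z$ gives $\chi(n)=e(Q_D(n,v))$.

\step{Step 5: The Lipschitz bound.}
It remains to prove \eqref{eq:lip}. Since $|F|\le1$, we may assume that $|u|\le m^{-2}$. We use operator norms on $\ell^\infty$. The matrix $u$ is a product of at most $m^2$ factors $I+tE_{\alpha\beta}$ with $|t|\le|u|$, so $\snorm{u^{\pm1}-I}\le2m^2|u|$. Also $\snorm{B}\le m$ and $\snorm{B^{-1}}\le\sum_{l<m}\snorm{I-B}^l\le m^m$. Hence $\wt{u}=BuB^{-1}$ satisfies $\snorm{\wt{u}^{\pm1}-I}\le2m^{m+3}|u|$. Now
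\[F(ux\Gamma)-F(x\Gamma)=\sum_{\zeta\in Bx\Z^m}\big(\rho(\wt{u}\zeta)-\rho(\zeta)\big),\]
and at most four terms are nonzero. In each of them, one of $\zeta$ and $\wt{u}\zeta$ lies in the support of $\rho$ and so has norm $O(1)$. This gives $\snorm{\wt{u}\zeta-\zeta}_\infty=O(m^{m+3}|u|)$. Since $\rho$ has Lipschitz constant $O(m)$, we obtain \eqref{eq:lip} with $K=O(m^{m+4})$. This is moderate because $m\le L^{O(1)}$.
\end{proof}

\end{document}
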